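\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{dsfont}

\theoremstyle{plain}\newtheorem{theo}{Theorem}
\theoremstyle{plain}\newtheorem{lem}{Lemma}[section]
\theoremstyle{plain}\newtheorem{prop}[lem]{Proposition}

\newcommand{\N}{{\mathds N}}
\newcommand{\R}{{\mathds R}}
\newcommand{\Z}{{\mathds Z}}
\newcommand{\one}{\mathds{1}}

\begin{document}

\title[Random Walk on a Partially Oriented Lattice]{The $(\log t)^{2/3}$ Law for the Random Walk on a Partially Oriented Manhattan Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} Give every horizontal line of $\Z^3$ a random direction and leave the vertical lines undirected. Each horizontal coordinate of the random walk on this lattice is essentially a random walk in random scenery, driven by the other two coordinates. Ledger, T\'oth and Valk\'o predicted a mean square displacement of order $t(\log t)^{2/3}$. We prove this prediction and find the exact constant. We also show that for almost every orientation, the rescaled walk converges to a Brownian motion.
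\end{abstract}

\maketitle

\section{Introduction}

Let $(Y_s)_{s\geq0}$ be a random walk with occupation times $N_t(y)=\int_0^t\one_{\{Y_s=y\}}ds$, and let $(\xi(y))_y$ be iid centered random variables. The cumulated random walk in random scenery is
\begin{equation}\label{rwrs}
\int_0^t\xi(Y_s)ds=\sum_yN_t(y)\xi(y).
\end{equation}
If walk and scenery are independent, the right side is, conditional on the walk, a weighted sum of independent variables. Its covariances are then sums of products of occupation times. This observation underlies the limit theorems of Kesten and Spitzer \cite{kest} and Borodin \cite{boro} on the line and of Bolthausen \cite{bolt} in the plane, where the variance has order $t\log t$. Wendler \cite{wend} used it to obtain the limit of the sequential empirical process. It also solves the model of Matheron and de Marsily \cite{math}, in which the lines of one coordinate direction are randomly oriented and all other lines are undirected.

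Independence is lost as soon as two directions are oriented. We consider the following model of Ledger, T\'oth and Valk\'o \cite{ledg}. For $x=(x_1,x_2,x_3)\in\Z^3$ put
\begin{equation}
\xi_1(x)=\xi_1(x_2,x_3),\qquad \xi_2(x)=\xi_2(x_1,x_3),
\end{equation}
where the variables on the right sides are independent and uniform on $\{-1,1\}$. The walk $X_t=(X^1_t,X^2_t,X^3_t)$ starts at $0$. From $x$ it jumps to each of $x+\xi_1(x)e_1$ and $x+\xi_2(x)e_2$ at rate $1$, and to each of $x\pm e_3$ at rate $\frac12$. Up to a martingale with variance $t$, the coordinate $X^1_t$ is the sum (\ref{rwrs}) for the scenery $\xi_1$ along the path $(X^2,X^3)$. In the same way, $X^2$ is such a sum along $(X^1,X^3)$, so each of the two paths depends on the scenery that it reads.

It is shown in \cite{ledg} that for small $\lambda>0$
\begin{equation}\label{ltv}
C^{-1}\lambda^{-2}\sqrt{\log\lambda^{-1}}\leq\int_0^\infty e^{-\lambda t}E|X_t|^2dt\leq C\lambda^{-2}\log\lambda^{-1},
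\end{equation}
and a scaling argument there predicts that $E|X_t|^2$ has order $t(\log t)^{2/3}$. We are not aware of any improvement of (\ref{ltv}). The lattices in which all lines are oriented behave differently. They satisfy a central limit theorem in dimension four and higher (Kozma and T\'oth \cite{kozm}), and recent work on them is due to Nguyen \cite{nguy} in dimension three and to Bou-Rabee and Peres \cite{bour} in dimension two.

Logarithmic superdiffusivity has been established for several other systems. Yau \cite{yau} found the exponent $2/3$ for the planar asymmetric exclusion process, and Cannizzaro, Moulard and Toninelli \cite{cann2} proved a central limit theorem with this exponent for the planar stochastic Burgers equation. For a Brownian particle in the curl of the planar Gaussian free field the exponent is $1/2$, see Cannizzaro, Haunschmid-Sibitz and Toninelli \cite{cann} and Chatzigeorgiou, Morfe, Otto and Wang \cite{chat}. Armstrong, Bou-Rabee and Kuusi \cite{arms} obtained a quenched invariance principle for a class of isotropic drifts containing that one. These results do not cover an anisotropic, non-Gaussian drift which is constant along lines.

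We will prove the prediction of \cite{ledg}. Since we cannot condition on the true walk, we split the scenery into frequency bands and let each band be read by an auxiliary walk which is independent of it. Averaging over these walks weights the scenery by mean occupation times, in a form resembling the sums in \cite{kest,wend}. The resulting sums are combined into an approximate corrector by a scale-by-scale expansion. The idea of such an expansion is taken from \cite{chat}, and approximate solutions of the generator equation in a chaos decomposition are also used in \cite{cann2}. The passage from correctors to martingales goes back to Kipnis and Varadhan \cite{kipn}. Two features of our construction are specific to the model. A parity cancellation carries the Gaussian computation over to random signs without any error. Moreover, the bands involve only horizontal frequencies, so the corrector depends on few horizontal layers, and this gives the almost sure result.

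\section{Main Results}

We write $P^\xi$ and $E^\xi$ for probability and expectation given the orientations, and $P$ and $E$ when the orientations are averaged as well. Let
\begin{equation}
\kappa:=\Big(\frac{3}{2\pi}\Big)^{2/3}.
\end{equation}

\begin{theo}\label{theo1} For $a=1,2$, as $t\rightarrow\infty$,
\begin{equation}
E(X^a_t)^2=\kappa\, t(\log t)^{2/3}+O\big(t(\log t)^{1/2}(\log\log t)^2\big).
\end{equation}
In particular, $E|X_t|^2\sim2\kappa\, t(\log t)^{2/3}$.
\end{theo}

\begin{theo}\label{theo2} For almost every $\xi$, we have $E^\xi(X^a_t)^2\sim\kappa\, t(\log t)^{2/3}$ for $a=1,2$, and under $P^\xi$
\begin{equation}\label{ip}
\bigg(\frac{X^1_{st}}{\sqrt{\kappa t}\,(\log t)^{1/3}},\ \frac{X^2_{st}}{\sqrt{\kappa t}\,(\log t)^{1/3}},\ \frac{X^3_{st}}{\sqrt t}\bigg)_{s\in[0,1]}\Rightarrow(B_s)_{s\in[0,1]}
\end{equation}
in the space $D([0,1],\R^3)$, where $B$ is a standard Brownian motion in $\R^3$.
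\end{theo}

The constant has a simple heuristic explanation. If $(X^2,X^3)$ were independent of $\xi_1$ with variance rates $\sigma^2$ and $1$, then (\ref{rwrs}) would gain the variance rate $1/(\pi\sigma)$ per unit of $\log t$. By symmetry, this gain should equal the growth of $\sigma^2$, which leads to $\sigma^3=\frac3{2\pi}\log t$.

Both theorems rest on one proposition, for which we need some notation. For a function $F$ of the scenery let $\tau_xF(\xi)=F(\xi(x+\cdot))$, and put
\begin{equation}
\nabla_\nu=\tau_{e_\nu}-1,\quad\partial_\nu=\tfrac12(\tau_{e_\nu}-\tau_{-e_\nu}),\quad\Delta_\nu=\tau_{e_\nu}+\tau_{-e_\nu}-2,\quad\Delta=\sum_{\nu=1}^3\Delta_\nu.
\end{equation}
We abbreviate $\xi_\nu(0)$ by $\xi_\nu$. As $\xi_\nu$ is invariant under $\tau_{e_\nu}$, the process $\eta_s=\xi(X_s+\cdot)$ has the generator
\begin{equation}\label{gen}
GF=\tfrac12\Delta F+\sum_{\nu=1}^2\xi_\nu\partial_\nu F=\tfrac12\Delta F+\sum_{\nu=1}^2\partial_\nu(\xi_\nu F).
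\end{equation}
The last sum is antisymmetric in $L^2$. Hence $\eta$ is stationary under $P$, and its time reversal has the generator $G^*=\Delta-G$. Let $\rho_y(\xi)\in[0,1]$ denote the rate of the step $y\in\{\pm e_1,\pm e_2,\pm e_3\}$ from the origin. The reversed process has the rates $\rho_{-y}$.

Every $F\in L^2$ has a spectral measure $\mu_F$ on the torus $[-\pi,\pi]^3$, defined by $\langle F,\tau_xF\rangle=\int e^{ip\cdot x}\mu_F(dp)$. Functions of $p$ act on $L^2$ as multipliers, and $-\frac12\Delta$ is the multiplier $\sum_\nu(1-\cos p_\nu)$. Absolute values of frequencies are distances to $2\pi\Z$. Let $F=\sum_dF_d$ be the decomposition by degree, with respect to Walsh polynomials for a scenery of signs and Hermite polynomials for a Gaussian scenery. We write $\|\cdot\|$ for the $L^2$-norm and define, for $\theta\geq1$,
\begin{equation}
|F|_\theta^2=\sum_d\theta^d\|F_d\|^2,\qquad\|F\|_{-,\theta}=\big|(t^{-1}-\tfrac12\Delta)^{-1/2}F\big|_\theta,\qquad\|F\|_-=\|F\|_{-,1}.
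\end{equation}
Bonami's inequality \cite{bona} states that $\|F\|_q\leq|F|_{q-1}$ for $q\geq2$.

From now on, $t$ is large and
\begin{equation}
\ell=\log t,\qquad h=(\log\ell)^2.
\end{equation}
Constants $C,c>0$ do not depend on $t$ and may change between occurrences. Note that $\ell^Ce^{-ch}$ decays faster than every power of $\ell$. By a layer we mean the orientations of all lines with a given value of $x_3$. We call $F$, which may depend on $t$, \emph{local} if $\|F\|_{5/2}\leq\ell^C$ and $F$ has $L^2$-distance at most $Ce^{-h}$ from a function of the layers $|x_3|\leq C\sqrt t\,e^{-h/2}$.

\begin{prop}\label{prop1} For every large $t$ there is $U\in L^2$ of finite degree, with a decomposition $R:=\xi_1+GU=R_0+R_1$, such that the following holds.
\begin{enumerate}
\item[(i)] $2\langle\xi_1,U\rangle=\kappa\ell^{2/3}+O(h)$ and $\|U\|^2\leq\ell^Ce^{-2h}t$.
\item[(ii)] $R_0$ has degree one, $\|R_0\|_-^2\leq Ch$, and $\|R_1\|_{-,\theta}^2\leq Ch^2\ell^{\theta/3}$ for $\theta\in\{1,\frac32\}$.
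\item[(iii)] $R_1=-\frac12\Delta V$ for some $V\in L^2$ with $\|\nabla_\nu V\|\leq Ch\ell^{1/6}$, and all $\nabla_\nu U$ and $\nabla_\nu V$ are local.
\end{enumerate}
\end{prop}

\section{Lemmas on occupation times}

In the first two lemmas, the variables $\xi_1(x_2,x_3)$ and $\xi_2(x_1,x_3)$ are independent standard Gaussians. Put
\begin{equation}
m=\Big\lfloor\frac{\ell}{2h}\Big\rfloor-1,\qquad\epsilon_j=e^{-hj},\qquad\sigma_j=\Big(\frac{3hj}{\pi}\Big)^{1/3},
\end{equation}
so that
\begin{equation}\label{epsm}
\sqrt t\,e^{-2h}\leq\epsilon_m^{-1}\leq\sqrt t\,e^{-h},\qquad\sigma_m^2=\kappa\ell^{2/3}+O(1).
\end{equation}
Let $a\in\{1,2\}$, $b=3-a$ and $1\leq j\leq m$. The $j$-th band of the scenery $\xi_a$ is
\begin{equation}
\xi_a^j=\one_{\{\epsilon_j<|p_b|\leq\epsilon_{j-1}\}}\,\xi_a .
\end{equation}
The stationary fields generated by different $\xi_a^j$ are independent. We let $\xi_a^j$ be read by an independent random walk in the plane spanned by $e_b$ and $e_3$, with generator
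\begin{equation}
G_j=\tfrac12\Delta_b+\tfrac12(\sigma_j^2-1)\partial_b^2+\tfrac12\Delta_3
\end{equation}
and occupation times $N^j_s(y)$. Averaging (\ref{rwrs}) over this walk, we define
\begin{equation}
\varphi_a^j=\lim_{s\rightarrow\infty}\sum_yE\big[N^j_s(y)\big]\,\tau_y\xi_a^j,\qquad\psi_a^j=\partial_b\varphi_a^j.
\end{equation}
The operator $-G_j$ is the multiplier $g_j(p_b)+1-\cos p_3$, where
\begin{equation}
g_j(k)=1-\cos k+\tfrac12(\sigma_j^2-1)\sin^2k .
\end{equation}
It is bounded away from zero on the band. So the limit exists in $L^2$, and
\begin{equation}\label{poisson}
G_j\varphi_a^j=-\xi_a^j,\qquad\nabla_a\varphi_a^j=0.
\end{equation}
Let $\gamma_j=\langle\xi_a,\varphi_a^j\rangle$ and $\Gamma_j=\gamma_1+\ldots+\gamma_j$, with $\Gamma_j=0$ for $j\leq0$.

\begin{lem}\label{lem1} Write $\varphi=\varphi_a^j$ and $\psi=\psi_a^j$. There is a constant $C_0$ such that, with $\alpha_j:=\frac1{3j}+C_0\epsilon_{j-1}^2$, we have uniformly in $j\leq m$
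\begin{gather}
0\leq\gamma_j\leq Ch,\qquad\Gamma_j=\tfrac12\sigma_j^2+O(h),\qquad\langle\xi_1,\psi\rangle=\langle\xi_2,\psi\rangle=0,\label{l1a}\\
\|\varphi\|^2\leq C\epsilon_j^{-2},\quad\|\nabla_\nu\varphi\|^2\leq Ch,\quad\|\psi\|^2\leq\alpha_j,\quad\|\nabla_\nu\psi\|^2\leq Ch\epsilon_{j-1}^2.\label{l1b}
\end{gather}
The parts of the linear forms $\varphi$ and $\psi$ which involve the layers $|x_3|>L:=\lceil\ell^3/\epsilon_m\rceil$ have norm at most $e^{-c\ell^3}$.
\end{lem}

\begin{proof} For $g>0$ and $z\in\Z$,
\begin{equation}\label{green}
\frac1{2\pi}\int_{-\pi}^\pi\frac{e^{iuz}\,du}{g+1-\cos u}=\frac{\zeta^{|z|}}{\sqrt{g(g+2)}},\qquad\zeta=1+g-\sqrt{g(g+2)}.
\end{equation}
For $|k|\leq1$ we have $2g_j(k)=\sigma_j^2k^2(1+O(k^2))$ and $g_j(k)\geq c\sigma_j^2k^2$. Taking $z=0$ gives
\begin{equation}
\gamma_j=\frac1\pi\int_{\epsilon_j}^{\epsilon_{j-1}}\frac{dk}{\sqrt{g_j(g_j+2)}}=\frac h{\pi\sigma_j}+O(\sigma_j\epsilon_{j-1}^2).
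\end{equation}
Since $\sum_{i\leq j}i^{-1/3}=\frac32j^{2/3}+O(1)$, the first two claims in (\ref{l1a}) follow. The third holds because $\xi_b$ is independent of $\psi$ and the multiplier which produces $\psi$ from $\xi_a$ is odd in $p_b$.

Differentiating (\ref{green}) with respect to $g$ at $z=0$, we get
\begin{equation}
\|\psi\|^2=\frac1\pi\int_{\epsilon_j}^{\epsilon_{j-1}}\frac{(1+g_j)\sin^2k}{(g_j(g_j+2))^{3/2}}dk\leq\frac h{\pi\sigma_j^3}+C\epsilon_{j-1}^2=\frac1{3j}+C\epsilon_{j-1}^2.
\end{equation}
The same integral without $\sin^2k$ equals $\|\varphi\|^2$ and is at most $C\epsilon_j^{-2}$. Moreover, $\|\nabla_\nu\varphi\|^2\leq2\langle\varphi,-G_j\varphi\rangle=2\gamma_j$ and $\|\nabla_\nu\psi\|\leq\epsilon_{j-1}\|\nabla_\nu\varphi\|$. Finally, $\zeta\leq e^{-c\epsilon_m}$ on the band. So by (\ref{green}) and Parseval's identity, the layers $|x_3|>L$ contribute at most $\epsilon_m^{-C}e^{-c\epsilon_mL}$.
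\end{proof}

We denote the Wick product by $\diamond$. Recall that $f\otimes F\mapsto f\diamond F$ extends to a linear map of norm $\sqrt{d+1}$ from the Hilbert tensor product of the first and the $d$-th chaos into the $(d+1)$-th chaos (see Janson \cite{jans}).

\begin{lem}\label{lem2} Let $\nu\in\{1,2\}$ and $\nu'=3-\nu$. Let $F_K$ be finitely many variables of degree $d$ which lie in mutually orthogonal shift invariant subspaces, and let $D_K\subset[-\pi,\pi]$ be symmetric Borel sets. Then
\begin{multline}
\Big\|\sum_K\big(\one_{D_K}(p_{\nu'})\xi_\nu\big)\diamond F_K\Big\|_-^2\\
\leq C(d+1)\sum_K\int\int_{D_K}\frac{dk}{\big(t^{-1}+|p_\nu|^2+|p_{\nu'}+k|^2\big)^{1/2}}\,\mu_{F_K}(dp).
\end{multline}
In particular, $\|\xi_\nu\diamond F\|_-^2\leq C(d+1)\ell\|F\|^2$ if $F$ has degree $d$.
\end{lem}

\begin{proof} The Wick product commutes with shifts and hence with multipliers. At the cost of the factor $d+1$, we may therefore replace $\diamond$ by $\otimes$, and then the summands are orthogonal. The spectral measure of a tensor product is the convolution of the two spectral measures. The one of $\one_{D_K}(p_{\nu'})\xi_\nu$ is a constant times Lebesgue measure on $\{ke_{\nu'}+ue_3:k\in D_K,|u|\leq\pi\}$. It remains to integrate over $u$.
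\end{proof}

In the next two lemmas, the scenery consists of signs and we consider time integrals along the true walk. For $F\in L^2$ let
\begin{equation}
M^F_s=F(\eta_s)-F(\eta_0)-\int_0^sGF(\eta_r)dr.
\end{equation}
This is a martingale with predictable bracket $\int_0^s\sum_y\big(\rho_y(\tau_yF-F)^2\big)(\eta_r)dr$. Given $T>0$, let $\hat M^F$ be the corresponding martingale of the reversed process $(\eta_{T-s})_{s\leq T}$. Since $G+G^*=\Delta$, we have the decomposition of Lyons and Zheng \cite{lyon}:
\begin{equation}\label{lz}
-\int_0^s\Delta F(\eta_r)dr=M^F_s+\hat M^F_T-\hat M^F_{T-s}\qquad(s\leq T).
\end{equation}

\begin{lem}\label{lem3} For $q\geq2$ and $1\leq T\leq t$,
\begin{align}
\Big\|\sup_{s\leq T}|M^F_s|\Big\|_q&\leq C_q\sqrt T\sum_\nu\|\nabla_\nu F\|_q,\label{l3a}\\
\Big\|\sup_{s\leq T}\Big|\int_0^sF(\eta_r)dr\Big|\Big\|_q&\leq C_q\sqrt T\,\|F\|_{-,q-1}.\label{l3b}
\end{align}
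\end{lem}

\begin{proof} The Burkholder--Rosenthal inequality bounds $E\sup_{s\leq T}|M_s|^q$ by a constant times $E\langle M\rangle_T^{q/2}+E\sum_{s\leq T}|M_s-M_{s-}|^q$. With stationarity, this gives (\ref{l3a}), and the same bound for $\hat M^F$. For (\ref{l3b}), write $F=T^{-1}w-\frac12\Delta w$. By (\ref{lz}), the left side is at most $\|w\|_q+C_q\sqrt T\sum_\nu\|\nabla_\nu w\|_q$. By Bonami's inequality, this is at most $C_q\sqrt T\,|(T^{-1}-\frac12\Delta)^{-1/2}F|_{q-1}$, and $T\leq t$.
\end{proof}

\begin{lem}\label{lem4} If $F$ and $F'$ are local and $H=\rho_yFF'$, then
\begin{equation}
E\sup_{s\leq t}\Big|\int_0^sH(\eta_r)dr-sEH\Big|\leq te^{-ch}.
\end{equation}
\end{lem}

\begin{proof} Take the approximation of $F$ by a function of the layers $|x_3|\leq C\sqrt te^{-h/2}$, truncate it at $\pm e^{h/16}$, and call the result $F_\circ$. The bound on $\|F\|_{5/2}$ yields $\|F-F_\circ\|\leq\ell^Ce^{-h/64}$. Define $F'_\circ$ in the same way. Replacing $H$ by $\rho_yF_\circ F'_\circ$ changes the left side by at most $te^{-ch}$.

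Let $H_\circ=\rho_yF_\circ F'_\circ-E[\rho_yF_\circ F'_\circ]$. Different layers are independent, so $\langle H_\circ,\tau_xH_\circ\rangle=0$ for $|x_3|>C\sqrt te^{-h/2}$. Let $W$ be the position of the walk with generator $\frac12\Delta$ at an independent exponential time with mean $t$. Then $P(W_3=z)\leq C/\sqrt t$ for every $z$, and thus
\begin{equation}
\|H_\circ\|_-^2=t\,E\langle H_\circ,\tau_WH_\circ\rangle\leq Cte^{h/4}e^{-h/2}.
\end{equation}
Now apply (\ref{l3b}) with $q=2$.
\end{proof}

\section{Proof of the Main Results}

\begin{proof}[Proof of Proposition \ref{prop1}] We first construct a corrector $u$ for the Gaussian scenery, where $G$ is the operator given by (\ref{gen}). We then transfer it to signs and check locality.

\emph{The construction.} A chain is a sequence $J=(j_1,\ldots,j_d)$ in $\{1,\ldots,m\}$ with $j_{i+1}\leq j_i-2$. Put $|J|=d$, and let $a_i=1$ for odd $i$ and $a_i=2$ for even $i$. For a nonempty chain we always write
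\begin{equation}
J'=(j_1,\ldots,j_{d-1}),\quad j=j_d,\quad a=a_d,\quad b=3-a,\quad\varphi=\varphi_a^j,\quad\psi=\psi_a^j.
\end{equation}
For the empty chain we set $j=m+2$, $a=2$ and $b=1$. Define
\begin{equation}
\Psi_J=\prod_{i=1}^d\psi_{a_i}^{j_i},\qquad A_J=\prod_{i=1}^d\alpha_{j_i},\qquad u_J=\Psi_{J'}\varphi,\qquad u=\sum_{J\neq\emptyset}u_J,
\end{equation}
with empty products equal to $1$. The factors belong to different bands and are independent. So these products are Wick products, and $\|\Psi_J\|^2\leq A_J$. As $\sum_{i\leq m}\alpha_i\leq\frac13\log m+C$, summing over all subsets of $\{1,\ldots,m\}$ gives, for $\theta\in\{1,\frac32\}$,
\begin{equation}\label{weights}
\sum_J(|J|+1)\theta^{|J|}A_J\leq\Big(1+\theta\sum_{i=1}^m\alpha_i\Big)\prod_{i=1}^m(1+\theta\alpha_i)\leq C\ell^{\theta/3}\log\ell,
\end{equation}
and $\sum_J\theta^{|J|}A_J\leq C\ell^{\theta/3}$. It also follows that $\sum_{J\neq\emptyset}\theta^{|J|}A_{J'}\leq\ell^C$.

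Let $\mathcal H_J$ be the closed span of the products $\prod_i\tau_{x^{(i)}}\xi_{a_i}^{j_i}$ with $x^{(i)}\in\Z^3$. These spaces are shift invariant and mutually orthogonal. Frequencies add up in a product, and a factor made from $\xi_\nu$ does not contribute to $p_\nu$. So for $J\neq\emptyset$, the spectral measures of the elements of $\mathcal H_J$ are carried by the set where
\begin{equation}\label{support}
|p_b|\geq\epsilon_j/2,\qquad|p_a|\leq2\epsilon_{j+1},\qquad\text{and }|p_a|\geq\epsilon_m/2\ \text{ if }|J|\geq2.
\end{equation}
In particular, $\|F\|_-\leq C\epsilon_j^{-1}\|F\|$ for $F\in\mathcal H_J$.

The factors of $\Psi_{J'}$ come from bands with index $i\geq j+2$. For these, (\ref{l1b}) and $\alpha_i\geq1/(3m)$ give $\|\nabla_\nu\psi^i_{a'}\|^2\leq Chm\,\epsilon_{j+1}^2\alpha_i$, where $a'\in\{1,2\}$. Shifting one factor at a time, we obtain
\begin{equation}\label{slow}
\|\nabla_\nu\Psi_{J'}\|^2\leq\ell^C\epsilon_{j+1}^2A_{J'}.
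\end{equation}
Define $E_J,E_{J,\nu},E'_J\in\mathcal H_J$, for $\nu=1,2$, by
\begin{align}
\tfrac12\Delta u_J&=\Psi_{J'}\tfrac12\Delta\varphi+E_J,\\
\partial_\nu u_J&=\one_{\{\nu=b\}}\Psi_J+E_{J,\nu},\\
\partial_b\Psi_J&=\Psi_{J'}\partial_b^2\varphi+E'_J.
\end{align}
To estimate them, we use the product rules
\begin{gather}
\Delta_\nu(FF')-F\Delta_\nu F'=(1-\tau_{-e_\nu})\big((\nabla_\nu F)F'\big)+(\nabla_\nu F)(\nabla_\nu F'),\\
\|\partial_\nu(FF')-F\partial_\nu F'\|\leq\|\nabla_\nu F\|\,\|F'\|,
\end{gather}
where in the second one $F$ and $F'$ belong to independent fields. The operators $1-\tau_{-e_\nu}$ and $\partial_\nu$ have norm at most $\sqrt2$ from $\|\cdot\|$ to $\|\cdot\|_-$. Together with (\ref{l1b}), (\ref{support}), (\ref{slow}) and $\epsilon_{j+1}/\epsilon_j=e^{-h}$, this shows
\begin{equation}\label{errors}
\|E_J\|_-^2+\|E_{J,\nu}\|^2+\|E'_J\|_-^2\leq\ell^Ce^{-2h}A_{J'}.
\end{equation}

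\emph{The remainder.} By (\ref{l1a}), the last factor of $u_J$ is the only one which can be correlated with $\xi_1$ or $\xi_2$. Wick's formula thus reads
\begin{equation}
\xi_\nu u_J=\xi_\nu\diamond u_J+\one_{\{\nu=a\}}\gamma_j\Psi_{J'}.
\end{equation}
Inserting this into the last expression in (\ref{gen}), we find
\begin{equation}
Gu_J=\tfrac12\Delta u_J+\sum_{\nu=1}^2\xi_\nu\diamond\partial_\nu u_J+\gamma_j\partial_a\Psi_{J'}.
\end{equation}
The extensions of a chain $J$ by one entry are the chains $(J,i)$ with $i\leq j-2$, and their last factor is made from $\xi_b$. So the terms $\gamma_j\partial_a\Psi_{J'}$ add up to $\sum_{J\neq\emptyset}\Gamma_{j-2}\partial_b\Psi_J$. Put
\begin{equation}
\delta_j=\Gamma_{j-2}-\tfrac12(\sigma_j^2-1),\qquad\tilde\xi_J=\xi_b-\sum_{1\leq i\leq j-2}\xi_b^i.
\end{equation}
By (\ref{poisson}),
\begin{equation}
\Psi_{J'}\big(\tfrac12\Delta\varphi+\tfrac12(\sigma_j^2-1)\partial_b^2\varphi\big)=-\xi_a^j\diamond\Psi_{J'}.
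\end{equation}
We group these terms according to $J'$, and arrive at $\xi_1+Gu=r_0+r_1$ with $r_0=\tilde\xi_\emptyset$ and
\begin{equation}\label{rem}
r_1=\sum_{J\neq\emptyset}\Big(\tilde\xi_J\diamond\Psi_J+\delta_j\partial_b\Psi_J+E_J+\tfrac12(\sigma_j^2-1)E'_J+\sum_{\nu=1}^2\xi_\nu\diamond E_{J,\nu}\Big).
\end{equation}

The last three kinds of terms contribute at most $\ell^Ce^{-2h}$ to $\|r_1\|_{-,\theta}^2$. This follows from (\ref{errors}), the orthogonality of the spaces $\mathcal H_J$, and the last claim of Lemma \ref{lem2} with $d\leq m$. Next, $\delta_j=O(h)$ by (\ref{l1a}), so
\begin{equation}
\Big\|\sum_{J\neq\emptyset}\delta_j\partial_b\Psi_J\Big\|_{-,\theta}^2\leq Ch^2\sum_J\theta^{|J|}A_J\leq Ch^2\ell^{\theta/3}.
\end{equation}
For the first kind, note that $\tilde\xi_J=\one_{D_J}(p_a)\xi_b$ with $D_J\subset\{|k|\leq\epsilon_{j-2}\}\cup\{|k|>1\}$. If $J\neq\emptyset$ and $p$ satisfies (\ref{support}), then
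\begin{equation}
\int_{D_J}\frac{dk}{(|p_b|^2+|p_a+k|^2)^{1/2}}\leq C\log\frac{\epsilon_{j-2}}{\epsilon_j}+C\leq Ch.
\end{equation}
We apply Lemma \ref{lem2} separately for each value of $|J|$, which determines $b$. By (\ref{weights}),
\begin{equation}
\Big\|\sum_{J\neq\emptyset}\tilde\xi_J\diamond\Psi_J\Big\|_{-,\theta}^2\leq Ch\sum_J(|J|+1)\theta^{|J|}A_J\leq Ch^2\ell^{\theta/3}.
\end{equation}
For the empty chain, the same lemma and (\ref{epsm}) give $\|r_0\|_-^2\leq C\log(2+\epsilon_m\sqrt t)+C\leq Ch$. So $r_0$ and $r_1$ satisfy the bounds in (ii). By orthogonality, Lemma \ref{lem1} and (\ref{slow}), we also have
\begin{equation}\label{ubounds}
\langle\xi_1,u\rangle=\Gamma_m,\qquad\|u\|^2\leq\ell^C\epsilon_m^{-2},\qquad|\nabla_\nu u|_{3/2}\leq\ell^C.
\end{equation}

Wick multiplication by $\xi_\nu$, or by a filtered version of it, does not change the frequency $p_\nu$. Also, $E_{J,a}=0$ if $|J|=1$. Therefore (\ref{support}) and (\ref{rem}) show that
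\begin{equation}\label{gap}
\mu_{r_1}\text{ is carried by }\{\max(|p_1|,|p_2|)\geq\epsilon_m/2\}.
\end{equation}

\emph{Transfer to signs.} The Gaussian $L^2$-space has an orthonormal basis consisting of products of Hermite polynomials in the single variables. Let $I$ be the linear map which sends such a product to the same monomial in the signs if every variable has degree at most one, and to $0$ otherwise. Then $I$ is a contraction which respects degrees and commutes with shifts. So it does not increase any of the norms $|\cdot|_\theta$ and $\|\cdot\|_{-,\theta}$, and it does not enlarge spectral supports.

Let $\nu\in\{1,2\}$. By (\ref{l1a}), the variable $\xi_\nu=\xi_\nu(0)$ has the coefficient $0$ in each of the linear forms $\psi_a^j$. Hence $u=F+\xi_\nu F'$, where $F$ and $F'$ do not depend on $\xi_\nu$. As $I$ annihilates $(\xi_\nu^2-1)F'$ and a sign has square $1$,
\begin{equation}
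I(\xi_\nu u)=\xi_\nu I(F)+I(F')=\xi_\nu I(u).
\end{equation}
By (\ref{gen}), this means $I(Gu)=GI(u)$. We put $U=I(u)$, $R_0=I(r_0)$ and $R_1=I(r_1)$. Claim (ii) is proved, and (i) follows from (\ref{ubounds}), (\ref{l1a}) and (\ref{epsm}).

\emph{Locality.} By (\ref{gap}), we can define
\begin{equation}\label{defV}
V=(-\tfrac12\Delta)^{-1}R_1=\int_0^\infty e^{s\Delta/2}R_1\,ds.
\end{equation}
Since $\epsilon_m^2\geq1/t$, we have $|\nabla_\nu V|_\theta\leq C\|R_1\|_{-,\theta}$. This gives the $L^2$-bound in (iii). Together with (\ref{ubounds}) and Bonami's inequality, it also gives $\|\nabla_\nu U\|_{5/2}+\|\nabla_\nu V\|_{5/2}\leq\ell^C$.

Write each $u_J$ as a Wick product, and remove from every factor the layers $|x_3|>L$. There are at most $2^m$ chains, and $\|f_1\diamond\cdots\diamond f_d\|\leq\sqrt{d!}\prod_i\|f_i\|$ for linear forms $f_i$. By Lemma \ref{lem1}, the total change of $u$ has norm at most $\exp(C\ell\log\ell-c\ell^3)\leq e^{-\ell^2}$. So $U$ is within $e^{-\ell^2}$ of a function of the layers $|x_3|\leq L$.

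Now $R_1=(\xi_1-R_0)+GU$, where the first term depends only on the layer $x_3=0$ and $G$ is bounded. Thus $R_1$ is within $Ce^{-\ell^2}$ of a function of the layers $|x_3|\leq L+1$, and $\|R_1\|\leq e^\ell$. By (\ref{gap}), the part $s>\ell^3\epsilon_m^{-2}$ of the integral (\ref{defV}) has norm at most $e^{-c\ell^3}$. For smaller $s$, the operator $e^{s\Delta/2}$ averages the shifts by the position of a simple random walk at time $s$. The third coordinate of this position exceeds $L$ in absolute value with probability at most $2e^{-c\ell^3}$. Hence $V$ is within $e^{-\ell^2/2}$ of a function of the layers $|x_3|\leq2L+1$. By (\ref{epsm}), $2L+2\leq\sqrt te^{-h/2}$, which completes the proof of (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}] Let $U^1=U$ be given by Proposition \ref{prop1}. Let $U^2$ be obtained from it by exchanging the first two coordinates, and put $U^3=0$. For almost every $\xi$, the process
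\begin{equation}\label{defZ}
Z^1_s=X^1_s+U(\eta_s)-U(\eta_0)-\int_0^sR(\eta_r)dr=X^1_s-\int_0^s\xi_1(\eta_r)dr+M^U_s
\end{equation}
is a square integrable martingale under $P^\xi$. Define $Z^2$ symmetrically, and let $Z^3=X^3$. The predictable brackets are
\begin{equation}\label{bracket}
\langle Z^\nu,Z^{\nu'}\rangle_s=\int_0^sQ_{\nu\nu'}(\eta_r)dr,\qquad Q_{\nu\nu'}=\sum_y\rho_yD^\nu_yD^{\nu'}_y,
\end{equation}
where $D^\nu_y=y_\nu+\tau_yU^\nu-U^\nu$ and $\nu,\nu'\in\{1,2,3\}$.

Let $\mathcal E=\langle U,-GU\rangle=\langle U,-\frac12\Delta U\rangle$. Then $\mathcal E=\langle\xi_1,U\rangle-\langle U,R\rangle$ and
\begin{equation}
|\langle U,R\rangle|\leq\big(\mathcal E+\|U\|^2/t\big)^{1/2}\|R\|_-.
\end{equation}
By Proposition \ref{prop1} (i) and (ii), it follows that $\sqrt{2\mathcal E}=\sqrt\kappa\,\ell^{1/3}+O(h\ell^{1/6})$. Furthermore, $E\sum_y\rho_y(\tau_yU-U)^2=2\mathcal E$ and $\sum_y\rho_yy_1^2=1$. The triangle inequality yields
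\begin{equation}\label{meanQ}
t^{-1/2}\|Z^1_t\|=(EQ_{11})^{1/2}=\sqrt\kappa\,\ell^{1/3}+O(h\ell^{1/6}).
\end{equation}
On the other hand, by (\ref{defZ}) and (\ref{l3b}),
\begin{equation}\label{close}
\|X^1_t-Z^1_t\|\leq2\|U\|+C\sqrt t\,\|R\|_-\leq C\sqrt t\,h\ell^{1/6}.
\end{equation}
So $\|X^1_t\|=\sqrt t\,(\sqrt\kappa\,\ell^{1/3}+O(h\ell^{1/6}))$, and we square this relation. The same holds for $X^2$ by symmetry, while $E(X^3_t)^2=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}] We will show that the errors in the martingale approximation are summable along $t=2^n$. Let $\Theta=\sup_{s\leq t}|X^1_s-Z^1_s|$. Our first aim is the bound
\begin{equation}\label{tail}
P\big(\Theta>C\sqrt t\,\ell^{1/4}\big)\leq C_A\ell^{-A}\qquad\text{for every }A>0.
\end{equation}
By (\ref{defZ}), there are three terms to consider: the integral of $R_0$, the integral of $R_1$, and $U(\eta_s)$.

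As $R_0$ has degree one, $\|R_0\|_{-,q-1}^2\leq C_qh$ for every $q\geq2$. So (\ref{l3b}) and Markov's inequality give a bound of the form (\ref{tail}) for the integral of $R_0$.

By (\ref{lz}) with $T=t$, the integral of $R_1=-\frac12\Delta V$ is controlled by the maxima of $|M^V|$ and $|\hat M^V|$. By Proposition \ref{prop1} (iii) and Lemma \ref{lem4}, both predictable brackets at time $t$ are at most $Cth^2\ell^{1/3}$, except on an event of probability $e^{-ch}$. We split each martingale into the compensated sum of its jumps of size at most $\sqrt t$ and the rest. By Doob's inequality, the maximum of the rest has second moment at most
\begin{equation}
Ct\sum_\nu E\big[(\nabla_\nu V)^2\one_{\{|\nabla_\nu V|>\sqrt t\}}\big]\leq\ell^Ct^{3/4}.
\end{equation}
For the first part, we use Bernstein's inequality for martingales with jumps bounded by $\beta$ (see Dzhaparidze and van Zanten \cite{dzha}):
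\begin{equation}
P\Big(\sup_{s\leq t}|M_s|\geq x,\ \langle M\rangle_t\leq v\Big)\leq2\exp\Big(-\frac{x^2}{2(v+\beta x)}\Big).
\end{equation}
With $\beta=\sqrt t$, $v=Cth^2\ell^{1/3}$ and $x=\sqrt t\,\ell^{1/4}$, the right side is at most $2\exp(-\ell^{1/7})$.

For the third term, divide $[0,t]$ into $k=\lceil e^h\rceil$ intervals of length $T=t/k$. The probability that $|U(\eta_s)|>\sqrt t$ at one of the end points is at most $(k+1)\|U\|^2/t\leq\ell^Ce^{-h}$. We have
\begin{equation}
U(\eta_s)-U(\eta_0)=M^U_s+\int_0^s(R-\xi_1)(\eta_r)dr,
\end{equation}
and $\|\xi_1\|_{-,3/2}^2\leq C\ell$ by direct integration. So by Lemma \ref{lem3}, the oscillation of $U(\eta_s)$ over one interval has $L^{5/2}$-norm at most $\ell^C\sqrt T$. The probability that one of these oscillations exceeds $\sqrt t$ is at most $\ell^Ck^{-1/4}$. This proves (\ref{tail}).

The identity $X^1_s-Z^1_s=\int_0^s\xi_1(\eta_r)dr-M^U_s$ and Lemma \ref{lem3} also give $\|\Theta\|_{5/2}\leq\ell^C\sqrt t$. With (\ref{tail}) and H\"older's inequality,
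\begin{equation}\label{sum1}
t^{-1}E\big[\Theta^2\one_{\{\Theta>C\sqrt t\,\ell^{1/4}\}}\big]\leq C\ell^{-2}.
\end{equation}
The same estimate holds for the second coordinate.

We turn to the martingales. All $D^\nu_y$ are local, so (\ref{bracket}) and Lemma \ref{lem4} yield
\begin{equation}\label{sum2}
t^{-1}E\sup_{s\leq t}\big|\langle Z^\nu,Z^{\nu'}\rangle_s-sEQ_{\nu\nu'}\big|\leq Ce^{-ch}.
\end{equation}
The bound on $\|D^\nu_y\|_{5/2}$ implies
\begin{equation}\label{sum3}
t^{-1}E\int_0^t\sum_y\Big(\rho_y(D^\nu_y)^2\one_{\{|D^\nu_y|>t^{1/4}\}}\Big)(\eta_r)dr\leq\ell^Ct^{-1/8}.
\end{equation}
Let $v_1=v_2=\sqrt\kappa\,\ell^{1/3}$ and $v_3=1$. The law of $X$ under $P$ is invariant under the reflection of any one coordinate, so $E[X^\nu_tX^{\nu'}_t]=0$ for $\nu\neq\nu'$. Since $tEQ_{\nu\nu'}=E[Z^\nu_tZ^{\nu'}_t]$, we conclude from (\ref{meanQ}) and (\ref{close}) that
\begin{equation}\label{cov}
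\frac{EQ_{\nu\nu'}}{v_\nu v_{\nu'}}\rightarrow\one_{\{\nu=\nu'\}}.
\end{equation}

The right sides of (\ref{sum1}), (\ref{sum2}) and (\ref{sum3}) are summable along $t=2^n$. Hence for almost every $\xi$, the left sides with $E^\xi$ in place of $E$ tend to zero along this sequence. Fix such a $\xi$. Then
\begin{equation}\label{qclose}
E^\xi\sup_{s\leq t}|X^\nu_s-Z^\nu_s|^2=o(tv_\nu^2).
\end{equation}
By (\ref{sum2}) and (\ref{cov}), the predictable brackets of the martingale $(Z^\nu_{st}/(v_\nu\sqrt t))_{\nu\leq3}$ converge in $P^\xi$-probability to $s$ times the identity matrix. By (\ref{sum3}), the conditional Lindeberg condition holds. These two properties imply weak convergence to a standard Brownian motion (Jacod and Shiryaev \cite{jaco}, Theorem VIII.3.33). With (\ref{qclose}), we obtain (\ref{ip}) along $t=2^n$.

An arbitrary $t$ can be written as $\beta2^n$ with $\beta\in(\frac12,1]$, and then $\log t\sim\log2^n$. Along any subsequence on which $\beta$ converges to some $\beta_0$, the process in (\ref{ip}) converges to $(\beta_0^{-1/2}B_{\beta_0s})_{s\in[0,1]}$. This is again a standard Brownian motion, so (\ref{ip}) holds in general. Finally, for $t=2^n$ and $a=1,2$, we have $E^\xi(Z^a_s)^2=E^\xi\langle Z^a\rangle_s=sv_a^2+o(tv_a^2)$ uniformly in $s\leq t$. We use this and (\ref{qclose}) for $s\in(t/2,t]$ to get $E^\xi(X^a_s)^2\sim\kappa\,s(\log s)^{2/3}$.
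\end{proof}

\begin{thebibliography}{99}

\bibitem{arms} S. Armstrong, A. Bou-Rabee, T. Kuusi, Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift, arXiv:2404.01115.

\bibitem{bolt} E. Bolthausen, A central limit theorem for two-dimensional random walks in random sceneries, \emph{Ann. Probab.} 17 (1989) 108--115.

\bibitem{bona} A. Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$, \emph{Ann. Inst. Fourier} 20 (1970) 335--402.

\bibitem{boro} A.N. Borodin, A limit theorem for sums of independent random variables defined on a recurrent random walk, \emph{Dokl. Akad. Nauk SSSR} 246 (1979) 786--787.

\bibitem{bour} A. Bou-Rabee, Y. Peres, The randomly oriented Manhattan lattice in 2D is transient, arXiv:2609.07621.

\bibitem{cann} G. Cannizzaro, L. Haunschmid-Sibitz, F. Toninelli, $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF, \emph{Ann. Probab.} 50 (2022) 2475--2498.

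\bibitem{cann2} G. Cannizzaro, Q. Moulard, F. Toninelli, Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension, preprint (2025).

\bibitem{chat} G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang, The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off, arXiv:2212.14244.

\bibitem{dzha} K. Dzhaparidze, J.H. van Zanten, On Bernstein-type inequalities for martingales, \emph{Stochastic Process. Appl.} 93 (2001) 109--117.

\bibitem{jaco} J. Jacod, A.N. Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem{jans} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{kest} H. Kesten, F. Spitzer, A limit theorem related to a new class of self similar processes, \emph{Z. Wahrsch. Verw. Gebiete} 50 (1979) 5--25.

\bibitem{kipn} C. Kipnis, S.R.S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, \emph{Comm. Math. Phys.} 104 (1986) 1--19.

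\bibitem{kozm} G. Kozma, B. T\'oth, Central limit theorem for random walks in doubly stochastic random environment: $H_{-1}$ suffices, \emph{Ann. Probab.} 45 (2017) 4307--4347.

\bibitem{ledg} S. Ledger, B. T\'oth, B. Valk\'o, Random walk on the randomly-oriented Manhattan lattice, \emph{Electron. Commun. Probab.} 23 (2018) 1--11.

\bibitem{lyon} T.J. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988) 249--271.

\bibitem{math} G. Matheron, G. de Marsily, Is transport in porous media always diffusive? A counterexample, \emph{Water Resour. Res.} 16 (1980) 901--917.

\bibitem{nguy} T.-M. Nguyen, Superdiffusivity of random walks on the three-dimensional randomly oriented Manhattan lattice, arXiv:2608.21701.

\bibitem{wend} M. Wendler, The sequential empirical process of a random walk in random scenery, \emph{Stochastic Process. Appl.} 126 (2016) 2787--2799.

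\bibitem{yau} H.-T. Yau, $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process, \emph{Ann. of Math.} 159 (2004) 377--405.

\end{thebibliography}

\end{document}
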